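\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cor}{\mathbf{k}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Oh}{\mathcal{O}^{\hbar}}
\newcommand{\Ot}{\mathcal{O}^{t,\hbar}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\gr}{\mathop{\mathrm{gr}}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\bnum}{\begin{enumerate}[{\rm(i)}]}
\newcommand{\enum}{\end{enumerate}}

\begin{document}

\title{Analytic deformation quantization and star-exponentials\\
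on complex Poisson manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Dito and Schapira constructed, on a complex cotangent bundle, an algebra of
analytic symbols containing the star-exponentials $\exp(t\hbar^{-1}P)$.
We extend their theorem to every complex Poisson manifold $X$, with no
assumption on the rank of the bracket. We obtain algebroids
$\W_X\subset\W^t_X$, to which Poisson isomorphisms lift. On Stein manifolds and
on real analytic manifolds they are given by a global star-product.
Conversely, we prove that Kontsevich's classification of star-products on an
open subset of $\C^d$ holds in the analytic class. This determines which
formal star-products have an analytic version.
\end{abstract}

\section*{Introduction}

The star-exponential $\exp(t\hbar^{-1}P)$ of \cite{BFFLS} contains arbitrarily
high powers of both $\hbar$ and $\hbar^{-1}$, and the coefficient of each of
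them is a series in $t$ which may diverge. Dito and Schapira \cite{D-S}
overcame this difficulty on cotangent bundles by using analytic symbols, that
is, series $\sum u_k\hbar^k$ with $|u_k|\le C^{k+1}k!$. Our aim is to prove
their theorem on all complex Poisson manifolds, and to determine the
star-products which have such an analytic version.

Their result \cite[Th.~4.2, Prop.~6.2]{D-S} embeds the algebra $\W_{T^*X}$ of
\cite{P-S} in a filtered algebra $\W^t_{T^*X}$ which has a symbol calculus, is
acted on by quantized symplectic transformations, and contains the exponentials
of the sections of order $0$. It rests on microdifferential operators
\cite{B-K,S-K-K}, which are not available for a general Poisson bracket. The
later results on factorial growth known to us are also symplectic. They concern
Berezin--Toeplitz quantization \cite{R-S-V,De,Ch} and resurgence for the Moyal
product \cite{G-G-S,L-S-S}. On a general Poisson manifold, Kontsevich's theory
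\cite{Ko1,Ko2} provides a formal algebroid (see also \cite{Ye,K-S}).
Convergence results for his formula were obtained in \cite{A-D-S} for linear
brackets and in \cite{Dh} for the sum over trees. We are not aware of an
analytic version of $\W$ itself in this generality, so it has to be constructed
along with $\W^t$.

In this paper, we attach to any complex Poisson manifold $X$ two algebroids
$\W_X$ and $\W^t_X$ with all the properties listed above
(Theorem~\ref{th:main}). When $X$ is Stein they come from a global star-product
on analytic symbols (Theorem~\ref{th:stein}), and consequently every real
analytic Poisson manifold carries such a product. We then prove a converse
(Theorem~\ref{th:class}): on an open subset of $\C^d$, analytic star-products
are classified by the Poisson structures $\Pi_0+\hbar\Pi_1+\cdots$ whose
coefficients are analytic symbols. As an application, the star-exponential is
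the ordinary exponential of $\hbar^{-1}$ times an analytic symbol, and its
action by conjugation extends as far as the Hamiltonian flow does.

The method is the following. We use the weighted norms of Nagumo \cite{Na},
which were applied to Gevrey series in \cite{CRSS}. A single inequality
(Lemma~\ref{le:basic}), combined with the bound of \cite{A-D-S} on the weights
of graphs, shows that the relevant components of the formality morphism are
bounded on one Banach algebra. To globalize, we use the connection of Cattaneo,
Felder and Tomassini \cite{C-F-T} and Fedosov's iteration \cite{Fe}, with actual
charts in place of formal ones. This connection has one derivative too many to
be bounded, but the Poincar\'e homotopy makes up for the loss. For the converse,
we recover the Poisson structure from the commutation relations between the
coordinates by a contraction argument.

Two limitations should be noted. Our analytic star-products are natural in the
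sense of \cite{G-R} by definition, and we do not know whether this condition is
automatic. Also, we do not classify the algebroids globally.

\section{Symbols}

Manifolds are second countable. On $\C^d$ we use the norm $|x|=\max|x_i|$. The
letter $C$ denotes constants which may change from line to line and never depend
on the parameter $\eps$ below.

\subsubsection*{The sheaves $\Oh_X$ and $\Ot_X$}

Let $X$ be a complex manifold. An \emph{analytic symbol} is a section
$\sum_{k\ge0}u_k\hbar^k$ of $\OO_X[[\hbar]]$ such that, on each compact set,
$|u_k|\le C^{k+1}k!$ for some $C$. These form a sheaf $\Oh_X(0)$. A section $u$
of $\OO_X[[\hbar]]$ is analytic if and only if $\hbar u$ is. We denote by
$\Ot_X(0)$ the sheaf of series
\begin{equation}\label{eq:Ot}
u=\sum_{j\ge0}u_j\frac{(t\hbar^{-1})^j}{j!},\qquad
u_j=\sum_{k\ge0}u_{j,k}\hbar^k,
\end{equation}
such that, on each compact set, $|u_{j,k}|\le C^{j+k+1}k!$ for some $C$.
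Inverting $\hbar$, which has order $-1$, we get filtered sheaves $\Oh_X$ and
$\Ot_X$. When $X$ is a point, $\Oh_X(0)$ and $\Oh_X$ are written $\cor(0)$ and
$\cor$.

These are the sheaves of \cite{D-S}, the second one being described through the
Laplace isomorphism of \cite[Th.~1.13]{D-S}. In particular, the coefficient of
each power of $\hbar$ in \eqref{eq:Ot} is holomorphic near $t=0$. The map
$u\mapsto\sum u_{j,0}z^j/j!$ identifies $\Ot_X(0)/\hbar\Ot_X(0)$ with the sheaf
$\OO_X^{\exp}$ of entire functions of exponential type in $z=t\hbar^{-1}$,
locally uniformly on $X$. We denote by $\iota\colon\Oh_X\to\Ot_X$ the inclusion
and by $\res\colon\Ot_X\to\Oh_X$ the evaluation at $t=0$.

\subsubsection*{The Banach algebras $B_\eps(U)$}

A \emph{weight} on a bounded open set $U\subset\C^d$ is a Lipschitz function
$\delta\colon\C^d\to[0,1]$ with $U=\{\delta>0\}$. On the polydisc
$U_r=\{|x|<r\}$ we always use
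\[
\delta_r(x)=\min(1,\,2-2|x|/r).
\]
For $f\in\OO(U)$ and $u=\sum u_k\hbar^k\in\OO(U)[[\hbar]]$, set
\[
|f|_p=\sup_U\delta^p|f|,\qquad
\|u\|=\|u\|_\eps=\sum_{k\ge0}\frac{\eps^k}{k!}|u_k|_{4k}.
\]
The series of finite norm form a Banach algebra $B_\eps(U)$ for the commutative
product. For tensors and forms we take the maximum over the components. The norm
does not increase when $\eps$ or $\delta$ decreases.

The elements of $B_\eps(U)$ are analytic symbols on $U$, and an analytic symbol
defined near $\overline U$ belongs to $B_\eps(U)$ for small $\eps$. Likewise, a
series \eqref{eq:Ot} is a section of $\Ot_X(0)$ if and only if, locally,
\begin{equation}\label{eq:Otnorm}
\|u_j\|_\eps\le C^{j+1}\quad\text{for some $\eps$, some $C$ and all $j$.}
\end{equation}

\begin{lemma}\label{le:basic}
Let $\kappa\ge1$ be a Lipschitz constant of $\delta$ and let $c=4e\kappa$.
\bnum
\item One has
$|\partial^\alpha f|_{4k+|\alpha|}\le
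c^{|\alpha|}\dfrac{(k+|\alpha|)!}{k!}|f|_{4k}$.
\item Let $\alpha_1,\dots,\alpha_q$ be multi-indices of lengths $a_i\le n$, with
$a=\sum a_i\le4n$. For $u_1,\dots,u_q\in B_\eps(U)$,
\[
\Big\|\hbar^n\prod_i\partial^{\alpha_i}u_i\Big\|
\le c^a\eps^n\,\frac{\prod_ia_i!}{n!}\prod_i\|u_i\|.
\]
\enum
\end{lemma}

\begin{proof}
(i) On the open disc of center $x$ and radius $\delta(x)/(\kappa(p+1))$ in a
coordinate direction, we have $\delta>\frac{p}{p+1}\delta(x)$. Cauchy's
inequality gives Nagumo's estimate
$|\partial_if|_{p+1}\le e\kappa(p+1)|f|_p$. Iterate it, and use
$4k+j\le4(k+j)$.

\noindent
(ii) We may assume $u_i=\hbar^{k_i}f_i$. Set $k=\sum k_i$. Since $\delta\le1$,
we have $|\cdot|_{4k+4n}\le|\cdot|_{4k+a}$. By (i), the left-hand side is at
most
\[
c^a\eps^n\,\frac{\prod_i(k_i+a_i)!}{(n+k)!}\prod_i\|u_i\|.
\]
It remains to note that
$\prod_i\frac{(k_i+a_i)!}{a_i!}\le\prod_i\frac{(k_i+n)!}{n!}
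\le\frac{(n+k)!}{n!}$.
\end{proof}

Let $R$ be a map from $\OO(U)[[\hbar]]^N$ to itself. We call it
\emph{$\hbar$-contracting} if, for all $k\ge0$, $y\equiv y'\bmod\hbar^k$ implies
$R(y)\equiv R(y')\bmod\hbar^{k+1}$. The equation $y=\omega+R(y)$ then has a
unique formal solution. We call $R$ \emph{small} if moreover, for every $M$,
there is $C$ such that for all small $\eps$, $R$ maps the open ball of radius
$M$ of $B_\eps(U)^N$ holomorphically into the ball of radius $C\eps$.

\begin{lemma}\label{le:fix}
If $R$ is small and $\omega\in B_{\eps_0}(U)^N$, the solution of $y=\omega+R(y)$
belongs to $B_\eps(U)^N$ for small $\eps$.
\end{lemma}

\begin{proof}
Take $M>\|\omega\|_{\eps_0}+2$. By Cauchy's inequality, the derivative of $R$
has norm at most $C\eps$ on the closed unit ball centered at $\omega$. For small
$\eps$, the map $y\mapsto\omega+R(y)$ is thus a contraction of this ball. Its
fixed point is the formal solution.
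\end{proof}

In our applications, $R$ is a uniform limit of continuous polynomial maps on
the ball, hence is holomorphic there.

\subsubsection*{Analytic operators}

An \emph{operator} is a series $A=\sum_{n\ge0}\hbar^nA_n$, where the $A_n$ are
holomorphic differential (or bidifferential) operators of finite order.

\begin{definition}
The operator $A$ is \emph{analytic} if it sends germs of analytic symbols to
germs of analytic symbols. It is \emph{natural} if $A_n$ has order at most $n$
in each argument.
\end{definition}

Both notions are independent of coordinates and stable under composition. We
state the next lemma for two arguments. It holds with the same proof for one.

\begin{lemma}\label{le:op}
Let $A$ be analytic. Then $A$ acts on $\Ot_X(0)$. In a chart, the coefficients
of $A_n=\sum a_{n\alpha\beta}\,\partial^\alpha\otimes\partial^\beta$ satisfy, on
each compact set,
\begin{equation}\label{eq:coef}
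|a_{n\alpha\beta}|\le C^{n+1}\frac{n!}{\alpha!\,\beta!}.
\end{equation}
\end{lemma}

\begin{proof}
Let $K$ be a compact subset of an open set $V$. The pairs $(f,g)$ of bounded
holomorphic functions on $V$ such that $\sup_K|A_n(f,g)|\le N^{n+1}n!$ for all
$n$ form a closed set. As $N$ ranges over the integers, these sets cover the
Banach space of all pairs. By Baire's theorem and bilinearity,
\[
\sup_K|A_n(f,g)|\le C^{n+1}n!\,\sup_V|f|\,\sup_V|g|.
\]
The first assertion follows, since
$A(u,v)_j=\sum_i\binom jiA(u_i,v_{j-i})$ and $n!\,k!\,l!\le(n+k+l)!$. For the
second, take $V$ of diameter at most $1$ and evaluate
$A_n((x-x_0)^\alpha,(x-x_0)^\beta)$ at $x_0\in K$.
\end{proof}

When the orders of the $A_n$ are at most $n+1$, the inequality
$|\alpha|!\le d^{|\alpha|}\alpha!$ allows us to replace $\alpha!\,\beta!$ with
$|\alpha|!\,|\beta|!$ in \eqref{eq:coef}.

\subsubsection*{Horizontal sections}

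Let $S\subset\C^q$ be a convex open neighborhood of $0$ and let $V\subset\C^d$
be open. We consider on $S\times V$ the relative forms
$\omega=\sum\omega_J(s,x)\,ds^J$, their differential $d_S$, and the Poincar\'e
homotopy
\[
I\omega=\sum_J\Big(\int_0^1r^{|J|-1}\omega_J(rs,x)\,dr\Big)\,i_s(ds^J),
\]
where $i_s$ is the contraction with $\sum s_j\partial_{s_j}$ and $I=0$ on
functions. One has $I^2=0$, $Id_S+d_SI=1$ in positive degree, and
$Id_Su=u-u|_{s=0}$ in degree $0$.

Let $S_0\Subset S$ be a convex open neighborhood of $0$, with Minkowski
functional $\mu$, and let $V_0\Subset V$ have a weight $\delta_0$. We give
$U=S_0\times V_0$ the weight $(1-\mu(s))\delta_0(x)$. Let $A$ be a matrix of
operators on $S\times V$, acting on relative forms, such that
\begin{equation}\label{eq:hypA}
\text{$A$ is analytic, $A_0=0$, and $A_n$ has order at most $n+1$.}
\end{equation}

\begin{lemma}\label{le:homotopy}
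On forms with coefficients in $B_\eps(U)$, one has $\|I\|\le C$ and, for small
$\eps$, $\|IA\|\le C\eps$.
\end{lemma}

\begin{proof}
Clearly $|I\omega|_0\le C|\omega|_0$. We have $|s|\le C\mu(s)$ and, for
$p\ge2$ and $0\le\mu<1$,
\[
\int_0^1\mu\,(1-r\mu)^{-p}\,dr\le\frac{(1-\mu)^{-p}}{p-1}.
\]
Hence $|I\omega|_p\le C|\omega|_p/(p-1)$, and $I$ is bounded.

For $|\alpha|\le n+1$ we have $n!\,(k+|\alpha|)!/|\alpha|!\le(k+n+1)!$. As
$n+1\le4n$ for $n\ge1$, \eqref{eq:coef} and Lemma~\ref{le:basic}~(i) give
\[
|A_n\omega|_{4(k+n)}\le C^n\frac{(k+n+1)!}{k!}|\omega|_{4k}.
\]
Applying $I$ gains a factor $C/(k+n+1)$. Thus $\|\hbar^nIA_n\|\le(C\eps)^n$, and
we sum over $n\ge1$.
\end{proof}

\begin{proposition}\label{pr:hor}
Let $\nabla=d_S+A$, where $A$ has degree $1$ and satisfies \eqref{eq:hypA}.
Assume $\nabla^2=0$ on functions. Then each section $f$ of $\Oh_V(0)$ on $V$
extends uniquely from $s=0$ to a section $u$ of $\Oh_{S\times V}(0)$ with
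$\nabla u=0$. The same holds for $\Ot(0)$. Moreover
$u=f+\sum_{n\ge1}\hbar^nT_n(s,x,\partial_x)f$ for some differential operators
$T_n$ independent of $f$.
\end{proposition}

\begin{proof}
A solution satisfies $u-f+IAu=I\nabla u=0$, so that $u=\sum_k(-IA)^kf$. This
gives uniqueness and the form of $u$. Conversely, this series satisfies
$u|_{s=0}=f$ and $I\nabla u=0$. Hence $\nabla u=Id_S\nabla u=-IA\nabla u$, and
$\nabla u=0$ since $\hbar$ divides $A$. The estimates follow from
Lemma~\ref{le:homotopy} and \eqref{eq:Otnorm}, as $S_0$ and $V_0$ are arbitrary.
\end{proof}

\section{The algebras $\W_\star$ and $\W^t_\star$}

\subsubsection*{Analytic star-products}

A \emph{star-product} on $X$ is an associative bidifferential operator $\star$,
with unit $1$, such that $f\star g\equiv fg\bmod\hbar$. An \emph{equivalence}
$T\colon\star\to\star'$ is an operator $T\equiv1\bmod\hbar$ with
$T(f\star g)=Tf\star'Tg$.

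\begin{definition}
An \emph{analytic star-product} is a star-product which is both natural and
analytic as an operator. An equivalence $T$ is \emph{analytic} if $T$ and
$T^{-1}$ are analytic. For an analytic star-product, we set
$\W_\star=(\Oh_X,\star)$ and $\W^t_\star=(\Ot_X,\star)$.
\end{definition}

The Leibniz product on $T^*\C^n$ is an example, and for it these are the
algebras of \cite{D-S}.

\begin{proposition}\label{pr:Wt}
Let $\star$ be an analytic star-product on $X$.
\bnum
\item If $U$ is relatively compact in a chart and $\eps$ is small, then
\begin{equation}\label{eq:banach}
\|f\star g-fg\|\le C\eps\,\|f\|\,\|g\|\qquad(f,g\in B_\eps(U)).
\end{equation}
\item $\W^t_\star$ is a filtered $\cor$-algebra in which $t$ is central, and
$\gr\W^t_\star\simeq\OO_X^{\exp}[\hbar,\hbar^{-1}]$. The maps $\iota$ and $\res$
are morphisms of filtered algebras, and $\res\circ\iota$ is the identity.
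\item An analytic equivalence induces an isomorphism of the algebras $\W^t$,
which commutes with $\iota$ and $\res$ and is the identity on $\gr$.
\item For each section $P$ of $\W_\star(0)$, the series
$\exp_\star(t\hbar^{-1}P)=\sum_jP^{\star j}(t\hbar^{-1})^j/j!$ is a section of
$\W^t_\star(0)$.
\enum
\end{proposition}

\begin{proof}
(i) The coefficient of $\hbar^n$ in $\star$ has at most $(n+1)^{2d}$ terms. For
$n\ge1$, each contributes at most $(C\eps)^n\|f\|\,\|g\|$, by \eqref{eq:coef}
and Lemma~\ref{le:basic}~(ii).

\noindent
(ii) and (iii) follow from Lemma~\ref{le:op}.

\noindent
(iv) By (i), we have locally $\|P^{\star j}\|\le(2\|P\|)^j$ for small $\eps$.
This is \eqref{eq:Otnorm}.
\end{proof}

The restriction on the order in (iv) is necessary. If $P$ has order exactly
$m>0$, then $P^{\star j}$ has order $jm$, whereas the coefficients $u_j$ of a
germ of $\Ot_X$ have bounded order.

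\subsubsection*{Kontsevich's formula}

Let $X$ be open in $\C^d$. We recall what we need from \cite{Ko1}. Let
$\xi_1,\dots,\xi_n$ be bivector fields, except for $2-m$ of them which are
vector fields ($0\le m\le2$). Then
\[
\U_n(\xi_1,\dots,\xi_n)(f_1,\dots,f_m)=\sum_\Gamma W_\Gamma\,\U_\Gamma .
\]
The oriented graphs $\Gamma$ have $n$ vertices carrying the $\xi_i$ and $m$
vertices carrying the $f_j$. One labeled edge starts from $\xi_i$ for each of
its indices, so that there are $\ell=2n+m-2$ edges. No edge joins a vertex to
itself, and no two edges have the same source and the same target. The function
$\U_\Gamma$ is a sum over the $d^\ell$ ways of attaching an index to each edge.
Each term is the product of the corresponding components of the $\xi_i$ and of
the $f_j$, every factor being differentiated once for each edge ending at it.

Up to a factor of modulus at most $1$,
\[
W_\Gamma=(2\pi)^{-\ell}\int\bigwedge_ed\phi_e .
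\]
The integral is over the configurations of $n$ points in the upper half-plane
and $m$ ordered real points, the first point being fixed at $\sqrt{-1}$. They
form an open subset of $\R^\ell$. For an edge $e$ from $p$ to $q$, the angle
$\phi_e$ is the argument of $Q_e=(q-p)(\bar q-p)$.

The $\U_n$ are components of an $L_\infty$-quasi-isomorphism $\U$ from
polyvector fields to polydifferential operators, equivariant under affine
transformations. For vector fields, $\U_1(\xi)=\xi$ and $\U_2(\xi,\eta)=0$. If
$\xi$ is a linear vector field and $n\ge2$, then $\U_n(\xi,\dots)=0$. For a
bivector field $\Pi$ and vector fields $\xi,\eta$ with coefficients in
$\OO_X[[\hbar]]$, set
\begin{align*}
f\star_\Pi g&=fg+\sum_{n\ge1}\frac{\hbar^n}{n!}\U_n(\Pi,\dots,\Pi)(f,g),\\
A_\Pi(\xi)&=\sum_{n\ge1}\frac{\hbar^n}{n!}\U_{n+1}(\xi,\Pi,\dots,\Pi),\\
F_\Pi(\xi,\eta)&=\sum_{n\ge1}\frac{\hbar^n}{n!}\U_{n+2}(\xi,\eta,\Pi,\dots,\Pi).
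\end{align*}
We normalize bivectors so that
$\U_1(\Pi)(f,g)=\frac12\sum\Pi^{ij}\partial_if\partial_jg$. Such conventions
affect the estimates only by factors $C^n$.

A \emph{formal Poisson structure} is such a $\Pi$ with $[\Pi,\Pi]=0$. We call a
tensor field \emph{analytic} if its coefficients are analytic symbols. In
particular, every holomorphic Poisson bivector is an analytic Poisson structure.
Kontsevich's theorem states that $\Pi\mapsto\star_\Pi$ is a bijection from
formal Poisson structures, modulo the transformations $\exp(\hbar L_v)$, onto
star-products modulo equivalence. Here $L_v$ is the Lie derivative along a
vector field with coefficients in $\OO(X)[[\hbar]]$. The theorem holds with
holomorphic coefficients on any open set $X$, because the formulas are universal
and the Hochschild complex of polydifferential operators is obtained from the
one with constant coefficients by tensoring with $\OO(X)$.

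The next lemma is due to Andler, Dvorsky and Sahi \cite{A-D-S}, who state it for
the graphs of the linear case. We recall their argument, which is general.

\begin{lemma}\label{le:weight}
One has $|W_\Gamma|\le2^\ell$.
\end{lemma}

\begin{proof}
By the area formula, it is enough to show that each fiber of the map $(\phi_e)$
to $(\R/2\pi\mathbb{Z})^\ell$ has at most $2^\ell$ regular points. A regular
point over $(c_e)$ is a nondegenerate solution of the $\ell$ real quadratic
equations $\mathrm{Im}(\exp(-\sqrt{-1}c_e)Q_e)=|Q_e|\sin(\phi_e-c_e)=0$. It is
therefore an isolated complex solution, and B\'ezout's theorem applies.
\end{proof}

\begin{proposition}\label{pr:graphs}
Let the $\xi_i$ and $f_j$ have coefficients in $B_\eps(U)$. They may depend on
additional holomorphic variables. With $C$ depending only on $U$ and its weight:
\bnum
\item
$\big\|\frac{\hbar^n}{n!}\U_n(\xi_1,\dots,\xi_n)(f_1,\dots,f_m)\big\|
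\le C^n\eps^n\prod\|\xi_i\|\prod\|f_j\|$.
\item If $n\ge2$ and the $f_j$ are coordinate functions, then\\
$\big\|\frac{\hbar^{n-1}}{n!}\U_n(\xi_1,\dots,\xi_n)(f_1,\dots,f_m)\big\|
\le C^n\eps^{n-1}\prod\|\xi_i\|$.
\enum
\end{proposition}

\begin{proof}
(i) Let $a_v$ be the number of edges ending at the vertex $v$. Then $a_v\le n$
and $\sum a_v=\ell\le2n$. There are at most $2^{3n+1}$ sequences $(a_v)$. A
graph is determined by the targets of its edges, so at most $\ell!/\prod a_v!$
graphs correspond to a given sequence. By Lemmas~\ref{le:basic}~(ii)
and~\ref{le:weight}, their total contribution is at most
\[
\frac1{n!}\cdot\frac{\ell!}{\prod a_v!}\cdot(2dc)^\ell\,\eps^n\,
\frac{\prod a_v!}{n!}\prod\|\xi_i\|\prod\|f_j\| .
\]
We conclude by $\ell!\le(2n)!\le4^n(n!)^2$.

\noindent
(ii) At a vertex carrying some $\xi_i$, we have $a_v\le n-1$. At a vertex
carrying a coordinate function, $a_v\le1\le n-1$ unless $\U_\Gamma=0$. Since
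$\ell\le4(n-1)$, the same proof applies with $n-1$ in place of $n$ in
Lemma~\ref{le:basic}~(ii).
\end{proof}

We sum these estimates for $\star_\Pi$, $\hbar A_\Pi(\xi)$ and
$\hbar^2F_\Pi(\xi,\eta)$, and note that $\U_n$ has order at most $n$ in each
$f_j$. This gives:

\begin{theorem}\label{th:local}
Let $\Pi$ be an analytic Poisson structure on $X\subset\C^d$ and let $\xi,\eta$
be analytic vector fields, all possibly depending on holomorphic parameters.
Then $\star_\Pi$ is an analytic star-product, $A_\Pi(\xi)$ satisfies
\eqref{eq:hypA}, and $F_\Pi(\xi,\eta)$ is an analytic symbol divisible by
$\hbar$.
\end{theorem}

Note that \eqref{eq:banach} also holds for $\star_\Pi$ when the bivector $\Pi$
is not Poisson, uniformly for $\|\Pi\|\le M$.

\section{The algebroid $\W^t_X$ on a Poisson manifold}

In this section, $X$ is any complex manifold of dimension $d$ with an analytic
Poisson structure $\Pi$. Recall from \cite{Ko2,K-S} that an algebroid is a
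linear stack which locally has objects, any two of them being locally
isomorphic. By a \emph{section} of an algebroid we mean an endomorphism of a
local object. An algebroid with a global object is equivalent to the one defined
by the sheaf of endomorphisms of this object.

\subsubsection*{Families of charts}

A \emph{family of charts} consists of a complex manifold $S$, a holomorphic
vector bundle $E\to S$ of rank $d$, an open set $\Omega\subset S\times X$, and a
locally biholomorphic map $\varphi\colon\Omega\to E$ over $S$. Let
$p\colon\Omega\to X$ be the projection, and let $d_S$ be the differential on the
forms relative to $p$.

Trivialize $E$ locally and use the coordinates $(s,y)$, $y=\varphi_s(x)$. Then
$d_S=d'+\theta$, where $d'$ is the differential in $s$ at fixed $y$ and
$\theta=\sum(d_S\varphi^i)\,\partial_{y_i}$. Applying Kontsevich's formulas in
the variable $y$, set
\[
\star=\star_\Pi,\qquad A=A_\Pi(\theta),\qquad D=d_S+A,\qquad
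F(a,b)=F_\Pi(\theta(a),\theta(b)),
\]
for $a,b$ tangent to $S$. A change of trivialization acts linearly on $y$ and
adds a linear vector field to $\theta$. Hence $\star$, $D$ and $F$ are defined
on all of $\Omega$. We extend $\star$ and $A$ to relative forms by graded
linearity over the forms on $S$.

The relations $d_S^2=0$, $d_S\Pi=0$ and $[\Pi,\Pi]=0$ say that $\theta+\hbar\Pi$
satisfies the Maurer--Cartan equation for $d'$. So does its image under $\U$,
which means that
\begin{equation}\label{eq:cft}
\text{$D$ is a derivation of $\star$},\qquad D^2=[F,\cdot\,]_\star,\qquad DF=0.
\end{equation}
This is the computation of \cite[Prop.~4.2]{C-F-T}. For a relative $1$-form
$\gamma$, set $Z_\gamma=F+D\gamma+\gamma\star\gamma$. By \eqref{eq:cft}, we have
the Bianchi identity $DZ_\gamma+[\gamma,Z_\gamma]_\star=0$.

\begin{definition}
Consider the following category over each open subset of $\Omega$. The objects
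are the relative $1$-forms $\gamma$ with coefficients in $\hbar\Oh_\Omega(0)$
such that $Z_\gamma=0$. The morphisms $\gamma\to\gamma'$ are the sections $u$ of
$\Oh_\Omega(0)$ such that
\[
Du+\gamma'\star u-u\star\gamma=0,
\]
and composition is given by $\star$. We denote the associated stack by
$\mathcal{A}$. Taking $u$ in $\Ot_\Omega(0)$, we get a stack $\mathcal{A}^t$.
\end{definition}

\begin{proposition}\label{pr:family}
\bnum
\item $\mathcal{A}$ and $\mathcal{A}^t$ are algebroids.
\item Let $\gamma,\gamma'$ be objects on $S'\times V\subset\Omega$, with $S'$
convex in a chart, and let $s_0\in S'$. Restriction to $s=s_0$ identifies the
sheaf of morphisms $\gamma\to\gamma'$ with $p^{-1}\Oh_V(0)$ for $\mathcal{A}$,
and with $p^{-1}\Ot_V(0)$ for $\mathcal{A}^t$. Composition becomes the product
$\star_\Pi$ of the chart $\varphi_{s_0}$.
\enum
\end{proposition}

\begin{proof}
We begin with (ii). Set
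$\nabla\omega=D\omega+\gamma'\star\omega-(-1)^{\deg\omega}\omega\star\gamma$.
Then $\nabla^2u=Z_{\gamma'}\star u-u\star Z_\gamma=0$, and $\nabla-d_S$
satisfies \eqref{eq:hypA} by Theorem~\ref{th:local}. Proposition~\ref{pr:hor}
applies on every convex open subset of $S'$, with any of its points as origin.
This proves (ii).

The morphisms $\gamma\to\gamma'$ and $\gamma'\to\gamma$ which restrict to $1$
are inverse to each other. It remains to find an object locally. On a product
neighborhood, let $\gamma\equiv0\bmod\hbar$ be the unique formal solution of
\begin{equation}\label{eq:gamma}
\gamma=-I(F+A\gamma+\gamma\star\gamma).
\end{equation}
With $\gamma=\hbar y$, this reads $y=-I(\hbar^{-1}F)+R(y)$, where
$R(y)=-IAy-\hbar I(y\star y)$. By Lemma~\ref{le:homotopy} and
\eqref{eq:banach}, $R$ is small. Hence $\gamma$ is analytic by
Lemma~\ref{le:fix}. Since $I\gamma=0$, we have $Id_S\gamma=\gamma$, so that
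$IZ_\gamma=0$. The Bianchi identity now gives
\[
Z_\gamma=Id_SZ_\gamma=-I(AZ_\gamma+[\gamma,Z_\gamma]_\star).
\]
As $\hbar$ divides $A$ and $\gamma$, we get $Z_\gamma=0$.
\end{proof}

\begin{corollary}\label{co:charts}
The products $\star_\Pi$ of two charts of $X$ are, locally, analytically
equivalent.
\end{corollary}

\begin{proof}
By affine equivariance, we may assume that the charts $\varphi_0$ and
$\varphi_1$ have the same $1$-jet at the point considered. Near this point,
$(1-s)\varphi_0+s\varphi_1$ is a family of charts over the disc $|s|<2$. There
are no nonzero relative $2$-forms, so $\gamma=0$ is an object. By
Propositions~\ref{pr:hor} and~\ref{pr:family}, the map $u|_{s=0}\mapsto u|_{s=1}$
on its endomorphisms is an analytic equivalence.
\end{proof}

\subsubsection*{The algebroids $\W_X$ and $\W^t_X$}

Choose a connection of type $(1,0)$ on $TX$ whose Christoffel symbols
$\Gamma_{ij}^k(x,\bar x)$ are real analytic. One may take the Chern connection
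of a real analytic Hermitian metric, which exists by Grauert's embedding theorem
\cite{Gr}. For fixed $z$, the functions $\Gamma_{ij}^k(x,\bar z)$ define a
holomorphic connection near $z$. It does not depend on the coordinates, by
analytic continuation of the transformation law.

For $y$ close to $z$, let $\varphi_{(y,\bar z)}$ be the inverse of the
exponential map of this connection at $y$. It takes values in $T_yX$. We obtain
a family of charts with $S=X\times\overline X$, defined on a neighborhood
$\Omega$ of the image of
\[
\sigma\colon X\to S\times X,\qquad \sigma(x)=((x,\bar x),x).
\]

\begin{definition}
We set $\W_X(0)=\sigma^{-1}\mathcal{A}$ and
$\W^t_X(0)=\sigma^{-1}\mathcal{A}^t$. The filtered $\cor$-algebroids $\W_X$ and
$\W^t_X$ are obtained by inverting $\hbar$.
\end{definition}

\begin{theorem}\label{th:main}
Let $X$ be any complex Poisson manifold or, more generally, a complex manifold
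with an analytic Poisson structure $\Pi$.
\bnum
\item One has $\gr\W_X\simeq\OO_X[\hbar,\hbar^{-1}]$ and
$\gr\W^t_X\simeq\OO^{\exp}_X[\hbar,\hbar^{-1}]$.
\item There are filtered $\cor$-linear functors
$\W_X\xrightarrow{\iota}\W^t_X\xrightarrow{\res}\W_X$ with
$\res\circ\iota\simeq\mathrm{id}$.
\item Up to equivalence, these data do not depend on the connection. Any
isomorphism $\psi\colon X\to Y$ preserving the Poisson structures lifts globally
to equivalences $\W_X\simeq\psi^{-1}\W_Y$ and $\W^t_X\simeq\psi^{-1}\W^t_Y$
which induce $\psi$ on $\gr$. Locally these are isomorphisms of filtered
algebras.
\item In any chart, the algebras of sections of $\W_X$ and $\W^t_X$ are locally
isomorphic to $(\Oh_X,\star_\Pi)$ and $(\Ot_X,\star_\Pi)$.
\item If $P$ is a section of $\W_X(0)$, then $\exp(t\hbar^{-1}P)$ is a
well-defined section of $\W^t_X(0)$.
\enum
\end{theorem}

\begin{proof}
Since $p\circ\sigma$ is the identity, (iv) follows from
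Proposition~\ref{pr:family} and Corollary~\ref{co:charts}. Modulo $\hbar$, the
equation of a morphism is $d_Su=0$, whatever the objects. With
Proposition~\ref{pr:family}~(ii), this gives (i). The maps $\iota$ and $\res$
commute with $D$ and $\star$, whence (ii). The series
$\sum P^j(t\hbar^{-1})^j/j!$ is intrinsic, and (v) follows from (iv) and
Proposition~\ref{pr:Wt}.

It remains to prove (iii). As $\psi$ transports connections, it is enough to
compare two connections $\Gamma_0$ and $\Gamma_1$ on $X$. The connections
$(1-\lambda)\Gamma_0+\lambda\Gamma_1$ give a family of charts with parameters
$(\lambda,y,\bar z)$, hence an algebroid $\mathcal{B}$ on $[0,1]\times X$. By
Proposition~\ref{pr:family}~(ii), restriction of forms identifies
$\mathcal{B}|_{\lambda=i}$ with the algebroid $\W_X(0)$ of $\Gamma_i$, for
$i=0,1$.

Let $q\colon[0,1]\times X\to X$ be the projection. By the same proposition, the
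sheaves of morphisms of $\mathcal{B}$ are locally constant along the fibers of
$q$. By proper base change, $q_*\mathcal{B}\to\mathcal{B}|_{\lambda=i}$ is fully
faithful. Given $x\in X$, cover $[0,1]\times\{x\}$ by finitely many sets
$J_a\times V$ carrying objects, the intervals $J_a$ forming a chain without
triple intersections. After shrinking $V$ and the overlaps, consecutive objects
are isomorphic, and they glue on $[0,1]\times V$. Thus $q_*\mathcal{B}$ locally
has objects, and $q_*\mathcal{B}\to\mathcal{B}|_{\lambda=i}$ is an equivalence.
The same argument applies to $\W^t$. The resulting equivalences commute with
$\iota$ and $\res$ and are the identity on $\gr$.
\end{proof}

In Darboux coordinates $(x,u)$, the product $\star_\Pi$ of a symplectic manifold
is the Moyal product. It is conjugate to the Leibniz product by
$\exp(\pm\frac\hbar2\sum\partial_{x_i}\partial_{u_i})$, and these operators are
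analytic by Cauchy's inequalities. So we recover locally the algebras of
\cite{D-S}.

\subsubsection*{The Stein case and the real case}

\begin{theorem}\label{th:stein}
Assume that $TX$ has a holomorphic connection, which is the case if $X$ is
Stein. Then there is an analytic star-product $*$ on $X$, with
$f*g-g*f\equiv\hbar\,\Pi(df,dg)\bmod\hbar^2$, such that $\W_X$ and $\W^t_X$ are
the algebroids defined by the sheaves of algebras $\W_*$ and $\W^t_*$.
\end{theorem}

\begin{proof}
(i) For a holomorphic connection, the charts do not depend on $\bar z$. We may
thus take $S=X$, with $\sigma$ the diagonal embedding. Setting $y=\exp_xw$
identifies a neighborhood of the diagonal with a neighborhood of the zero
section of $TX$, which we choose fiberwise convex. Then $d_S$ is the
differential along the fibers. The homotopy $I$ commutes with linear changes of
$w$, so it is globally defined.

The bases $dy$ and $dw$ of relative forms differ by an invertible holomorphic
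matrix. Hence \eqref{eq:hypA} and the boundedness of $\star$ still hold in the
variables $(w,x)$. The proof of Proposition~\ref{pr:family} then shows that
\eqref{eq:gamma} defines a global object $\gamma$.

\noindent
(ii) By Proposition~\ref{pr:hor}, each symbol $f$ on the diagonal extends
uniquely to an endomorphism $\tilde f$ of $\gamma$, and
$\tilde f\equiv f\circ p\bmod\hbar$. Let $f*g$ be the restriction of
$\tilde f\star\tilde g$ to the diagonal. By the same proposition, $*$ is a
star-product and an analytic operator, and the endomorphisms of $\gamma$ are
identified with $(\Oh_X(0),*)$ and $(\Ot_X(0),*)$. The commutator is that of
$\star$ modulo $\hbar^2$.

\noindent
(iii) Let us check that $*$ is natural. In local coordinates $(y,x)$, the
endomorphisms of $\gamma$ satisfy $\hbar\partial_{y_j}u=K_ju$, where
$K_j=-\hbar(A(\partial_{y_j})+[\gamma(\partial_{y_j}),\cdot\,]_\star)$ is
natural and divisible by $\hbar^2$. A natural operator $N$ divisible by
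$\hbar^k$ can be written
\[
N=N'+\sum_jN_j\,\hbar\partial_{y_j},
\]
where $N'$ and the $N_j$ are natural, $\hbar^k$ divides $N'$ and $\hbar N_j$,
and $N'$ involves only the derivations $\partial_{x_i}+\partial_{y_i}$, which
are tangent to the diagonal. On endomorphisms, $N$ acts as $N'+\sum N_jK_j$. The
last sum is natural and divisible by $\hbar^{k+1}$. Iterating, we see that the
restriction of $N\tilde g$ to the diagonal is a natural operator applied to $g$.
It remains to take for $N$ the left and right multiplications by $\tilde f$.
\end{proof}

A real analytic manifold has a fundamental system of Stein neighborhoods in its
complexification \cite{Gr}. Therefore:

\begin{corollary}
Let $M$ be a real analytic Poisson manifold and $X$ a complexification of $M$.
The bracket of $M$ is quantized by a globally defined star-product on
$\Oh_X|_M$. It extends to $\Ot_X|_M$, and this algebra contains the
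star-exponentials of all sections of order $0$.
\end{corollary}

\section{The classification of analytic star-products}

In this section, $X$ is open in $\C^d$, with coordinates $x_1,\dots,x_d$.

\subsubsection*{Gauge transformations}

Let $\Pi$ be a formal Poisson structure and let $v$ be a vector field with
coefficients in $\OO(X)[[\hbar]]$. For $s\in[0,1]$, set
\[
\Pi_s=\exp((s-1)\hbar L_v)\Pi,\qquad N_s=\hbar\,(v+A_{\Pi_s}(v)).
\]
The form $-\hbar v\,ds+\hbar\Pi_s$ satisfies the Maurer--Cartan equation. As in
\eqref{eq:cft}, $\partial_s-N_s$ is a derivation of the family of products
$\star_{\Pi_s}$. Solve $\partial_sG(s)=N_sG(s)$ with $G(0)=1$. Then $G_v=G(1)$
is an equivalence
\[
G_v\colon\star_{\exp(-\hbar L_v)\Pi}\to\star_\Pi .
\]

\begin{lemma}\label{le:gauge}
\bnum
\item For $\omega\in\OO(X)[[\hbar]]^d$, there is a unique $v$ such that
$G_vx_i=x_i+\hbar\omega_i$ for all $i$.
\item If $\Pi$ and $\omega$ are analytic, so is $v$.
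\item If $\Pi$ and $v$ are analytic, so are $\exp(-\hbar L_v)\Pi$ and the
equivalence $G_v$.
\enum
\end{lemma}

\begin{proof}
Write $G(s)x_i=x_i+\hbar y_i(s)$. Then $y_i(0)=0$ and
\[
\partial_sy_i=v_i+A_{\Pi_s}(v)x_i+N_sy_i .
\]
Hence $y(1)=v+R(v)$ with $R$ $\hbar$-contracting, which proves (i).

Now let $\Pi$ be analytic, $U\Subset X$, and $\|v\|\le M$ in $B_\eps(U)$. By
Lemma~\ref{le:basic}~(ii) with $n=1$, the operator $\hbar L_v$ has norm
$O(\eps)$. So the $\Pi_s$ remain bounded as $\eps\to0$. By
Proposition~\ref{pr:graphs}, the operator $N_s$ and the symbol
$A_{\Pi_s}(v)x_i$ have norm $O(\eps)$. Thus $G_v$ and $G_v^{-1}$ are bounded on
$B_\eps(U)$, which gives (iii). Moreover $R$ is small, and (ii) follows from
Lemma~\ref{le:fix}.
\end{proof}

\subsubsection*{Commutation relations}

For a word $w=i_1\dots i_n$ in the letters $1,\dots,d$, set $|w|=n$,
$x^w=x_{i_1}\cdots x_{i_n}$ and
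$x^{\star w}=x_{i_1}\star(x_{i_2}\star(\cdots\star x_{i_n}))$. The empty word
gives $1$. If a product, associative or not, satisfies \eqref{eq:banach} on
$U_\rho$ with $C\eps\le1$, then by induction
\begin{equation}\label{eq:words}
\|x^{\star w}-x^w\|\le\big((1+C\eps)^{|w|}-1\big)\rho^{|w|}
\le C\eps\,(2\rho)^{|w|}.
\end{equation}

\begin{lemma}\label{le:div}
Let $\star$ be an analytic star-product and $u$ an analytic symbol near $0$.
There exist $\eps_0,b>0$ and $c_w\in\cor(0)$ with
$\|c_w\|_{\eps_0}\le b^{|w|+1}$ such that
\[
u=\sum_wc_w\,x^{\star w}.
\]
The series converges in $B_\eps(U_\rho)$ when $\rho$, and then $\eps$, are small
enough.
\end{lemma}

\begin{proof}
Fix $r$ such that $\star$ and $u$ are defined near $\overline U_r$. For $f$ on
$U_r$ we have $f=f(0)+\sum x_i\Delta_if$, where
\[
\Delta_if=\big(f(0,\dots,0,x_i,\dots,x_d)-f(0,\dots,0,x_{i+1},\dots,x_d)\big)/x_i.
\]
Setting a coordinate to zero does not decrease $\delta_r$. Hence
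$\delta_r^p|\Delta_if|\le(4/r)|f|_p$ where $|x_i|\ge r/2$. This extends to
$|x_i|\le r/2$ by the maximum principle, since $\delta_r$ does not depend on
$x_i$ there. So $\|\Delta_i\|\le4/r$ on $B_\eps(U_r)$.

Set $\Theta f=f(0)+\sum x_i\star\Delta_if$. By \eqref{eq:banach},
$\|\Theta-1\|\le1/2$ for a small $\eps=\eps_0$. Inverting $\Theta$, we write any
$f\in B_{\eps_0}(U_r)$ as $c+\sum x_i\star f_i$, with $c\in\cor(0)$,
$\|c\|\le2\|f\|$ and $\|f_i\|\le(8/r)\|f\|$. By iteration,
\[
u=\sum_{|w|<n}c_wx^{\star w}+\sum_{|w|=n}x^{\star w}\star u_w,
\]
with $\|u_w\|\le(8/r)^{|w|}\|u\|$ and $\|c_w\|\le2\|u_w\|$. On $B_\eps(U_\rho)$,
for small $\eps$, left multiplication by $x_i$ has norm at most $2\rho$. The
last sum is then $O((16d\rho/r)^n)$, and tends to $0$ if $16d\rho<r$.
\end{proof}

\begin{proposition}\label{pr:rigid}
Let $\star$ be an analytic star-product on $X$, let $\Pi$ be a formal Poisson
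structure, and let $T\colon\star\to\star_\Pi$ be an equivalence with $Tx_i=x_i$
for all $i$. Then $\Pi$ is determined by $\star$, and both $\Pi$ and the
equivalence $T$ are analytic.
\end{proposition}

\begin{proof}
(i) The assertions are local. Since $T1=1$, we may translate and work near $0$.
By Lemma~\ref{le:div},
\[
\hbar^{-1}[x_i,x_j]_\star=\sum_wc^{ij}_w\,x^{\star w}\qquad(i<j)
\]
on some $U_\rho$, where we may assume $4db\rho\le1$. In particular the
coefficient of each power of $\hbar$ converges locally uniformly. The operator
$T$ is continuous for this convergence. Therefore
\begin{equation}\label{eq:rel}
\hbar^{-1}[x_i,x_j]_{\star_\Pi}=\sum_wc^{ij}_w\,x^{\star_\Pi w}.
\end{equation}

\noindent
(ii) We regard \eqref{eq:rel} as an equation for an arbitrary bivector $\Pi$ on
$U_\rho$, Poisson or not. It reads $\Pi=\omega+R(\Pi)$, where
$\omega^{ij}=\sum_wc_w^{ij}x^w$ belongs to $B_{\eps_0}(U_\rho)$ and
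\[
R(\Pi)^{ij}=\sum_wc^{ij}_w\,(x^{\star_\Pi w}-x^w)
-\big(\hbar^{-1}[x_i,x_j]_{\star_\Pi}-\Pi^{ij}\big).
\]
Let $\|\Pi\|\le M$ and let $\eps$ be small. By \eqref{eq:words}, the sum over
$w$ has norm at most $C\eps\sum_nb\,(2db\rho)^n\le2bC\eps$. The second term is
$O(\eps)$ by Proposition~\ref{pr:graphs}~(ii).

The same estimate, applied on smaller polydiscs to the truncations of $\Pi$ in
$\hbar$, shows that $R(\Pi)$ converges coefficientwise for every formal $\Pi$.
Each term of $R$ is $\hbar$ times a differential expression in $\Pi$, so $R$ is
$\hbar$-contracting. Hence $R$ is small. The solution of \eqref{eq:rel} is
therefore unique, and it is analytic by Lemma~\ref{le:fix}.

\noindent
(iii) By Theorem~\ref{th:local}, $\star_\Pi$ is analytic. Expand a germ of
analytic symbol as $u=\sum c_wx^{\star w}$. Then $Tu=\sum c_wx^{\star_\Pi w}$,
which is analytic near $0$ by \eqref{eq:words}. Exchanging $\star$ and
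$\star_\Pi$ gives the result for $T^{-1}$.
\end{proof}

\begin{theorem}\label{th:class}
Let $X$ be open in $\C^d$.
\bnum
\item Every analytic star-product on $X$ is analytically equivalent to
$\star_\Pi$ for some analytic Poisson structure $\Pi$.
\item Let $\Pi$ and $\Pi'$ be analytic Poisson structures. Then $\star_{\Pi'}$
and $\star_\Pi$ are analytically equivalent if and only if
$\Pi=\exp(\hbar L_v)\Pi'$ for some analytic vector field $v$.
\item A star-product is equivalent to an analytic one if and only if its
Kontsevich class contains an analytic Poisson structure.
\enum
\end{theorem}

\begin{proof}
(i) By Kontsevich's theorem, there is an equivalence $T\colon\star\to\star_\Pi$
with $\Pi$ formal. By Lemma~\ref{le:gauge}, there is $v$ with $G_vx_i=Tx_i$.
Apply Proposition~\ref{pr:rigid} to $G_v^{-1}T$.

\noindent
(ii) The condition is sufficient by Lemma~\ref{le:gauge}~(iii). Conversely, let
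$T\colon\star_{\Pi'}\to\star_\Pi$ be analytic. The field $v$ with $G_vx_i=Tx_i$
is analytic by Lemma~\ref{le:gauge}~(ii). Both $G_v^{-1}T$ and the identity of
$\star_{\Pi'}$ fix the coordinates. The uniqueness in
Proposition~\ref{pr:rigid} gives $\exp(-\hbar L_v)\Pi=\Pi'$.

\noindent
(iii) follows from (i) and Theorem~\ref{th:local}.
\end{proof}

Thus the algebras of Theorem~\ref{th:main} exhaust, locally, all the algebras
$\W^t_\star$. The condition in (iii) is a real restriction.

\begin{example}
On $\C^2$, let $\{x_1,x_2\}=c\,x_1x_2$, where $c\equiv1\bmod\hbar$ and
$c^2=\sum_k(k!)^2\hbar^k$. An equivalent structure has the form
$\{x_1,x_2\}=f$, with $f=c\,g_1g_2/\det(\partial g)$ and $g_i=\exp(\hbar v)x_i$.
The unique critical point $z\in\hbar\C[[\hbar]]^2$ of $f$ is the common zero of
$g_1$ and $g_2$, and the Hessian determinant of $f$ at $z$ is $-c^2$. If $f$
were analytic, Lemma~\ref{le:fix} for constant symbols, applied to $df(z)=0$
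with the unknown $\hbar^{-1}z$, would give $z\in\cor(0)^2$. Then $c^2$ would
belong to $\cor(0)$, which is false. So the corresponding star-product is not
equivalent to an analytic one.
\end{example}

\section{Applications}

Let $\star$ be an analytic star-product on a complex manifold $X$ and let $P$ be
an analytic symbol on $X$. We first describe the star-exponential more
precisely. On a cotangent bundle, the next result is a form of the analytic WKB
construction (see \cite{Sj}).

\begin{theorem}\label{th:wkb}
There is a unique germ along $\{0\}\times X$ of analytic symbol
$\Sigma(t,x,\hbar)$ on $\C\times X$ such that $\Sigma|_{t=0}=0$ and, as power
series in $t$,
\[
\exp_\star(t\hbar^{-1}P)=\exp(\hbar^{-1}\Sigma).
\]
\end{theorem}

\begin{proof}
(i) Uniqueness is clear, so we may work on small polydiscs $U_r$,
$r_0/2\le r\le r_0$. Left multiplication by $P$ is natural and analytic. Write
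it as $\sum_\alpha a_\alpha(\hbar\partial)^\alpha$. By \eqref{eq:coef}, the
coefficient of $\hbar^k$ in $a_\alpha$ is bounded by
$C^{k+|\alpha|+1}(k+|\alpha|)!/\alpha!$. Hence
$\|a_\alpha\|\le b^{|\alpha|+1}$ for some $b$ and all small $\eps$. By
Lemma~\ref{le:basic}, we may fix $\eps$ so that
$\|\hbar\partial_i\|\le1/(4b)$ for all $r$. Then
\[
H(\eta)=\sum_\alpha a_\alpha\,(\hbar\partial_1+\eta_1)^{\alpha_1}\cdots
(\hbar\partial_d+\eta_d)^{\alpha_d}1
\]
is holomorphic and bounded on the ball of radius $1/(4b)$ of $B_\eps(U_r)^d$,
uniformly in $r$. It is thus uniformly Lipschitz on the ball of radius $1/(8b)$.

\noindent
(ii) If $r'<r$, $x\in U_{r'}$ and $|y-x|\le(r-r')/2$, then
$\delta_r(y)\ge\delta_{r'}(x)$. Hence $\partial_i$ maps $B_\eps(U_r)$ to
$B_\eps(U_{r'})$ with norm at most $2/(r-r')$. So $\partial_xH$ is holomorphic
from a ball of fixed radius of $B_\eps(U_r)^d$ to $B_\eps(U_{r'})^d$, with bound
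and Lipschitz constant $C/(r-r')$. Under these hypotheses, the abstract
Cauchy--Kowalevski theorem \cite{Nir,Nis} provides a solution of
\[
\partial_t\eta=\partial_xH(\eta),\qquad\eta(0)=0,
\]
holomorphic near $t=0$ with values in $B_\eps(U_r)^d$, for any $r<r_0$.

\noindent
(iii) Set $\Sigma=\int_0^tH(\eta)\,dt$. This is an analytic symbol in $(t,x)$,
and $\partial_x\Sigma=\eta$. The series $u=\exp(\hbar^{-1}\Sigma)$ satisfies
$\hbar\partial_tu=H(\partial_x\Sigma)\,u=P\star u$ and $u|_{t=0}=1$. These
equations characterize the star-exponential.
\end{proof}

Let $\xi$ be the Hamiltonian vector field of $P$, that is, the operator
$\hbar^{-1}[P,\cdot\,]_\star$ modulo $\hbar$. Let $\Phi_t$ be its flow.

\begin{proposition}\label{pr:egorov}
Assume that the flow is defined on $S\times V$, where $S\subset\C$ is a convex
open neighborhood of $0$ and $V\subset X$ is open. For an analytic symbol $Q$ on
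$V$, set
\[
Q_t=\exp_\star(-t\hbar^{-1}P)\star Q\star\exp_\star(t\hbar^{-1}P).
\]
Then $Q_t\circ\Phi_t$ is the Taylor series at $t=0$ of an analytic symbol on the
whole of $S\times V$. Its value at any $t\in S$ defines an isomorphism of
filtered algebras $\W_\star|_V\simeq\Phi_t^{-1}\W_\star$.
\end{proposition}

\begin{proof}
We have $\hbar^{-1}[P,\cdot\,]_\star=\xi+A$, where $A$ satisfies
\eqref{eq:hypA}. The series $Q_t$ is the unique power series in $t$ which equals
$Q$ at $t=0$ and is annihilated by the derivation $\partial_t+\xi+A$. Pull back
by the locally biholomorphic map $(t,x)\mapsto(t,\Phi_t(x))$. This derivation
becomes $\partial_t+A'$, with $A'$ satisfying \eqref{eq:hypA} on $S\times V$.
Its solutions form an algebra for the pulled-back product. By
Proposition~\ref{pr:hor}, restriction of the solutions to any slice
$\{t\}\times V$ is an isomorphism.
\end{proof}

The star-exponential itself does not extend so far, even when the flow is
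complete. Hence $t$ cannot be made a global variable in Theorems~\ref{th:main}
and~\ref{th:wkb}.

\begin{example}
Take the Moyal product on $\C^2$ with $\{x_1,x_2\}=1$, and $P=x_1x_2$. One has
$P\star f(P)=Pf-\frac{\hbar^2}4(f'+Pf'')$. This leads to the classical formula
of \cite{BFFLS},
\[
\exp_\star(t\hbar^{-1}P)
=\frac1{\cosh(t/2)}\exp\big(2\hbar^{-1}\tanh(t/2)\,x_1x_2\big).
\]
It is singular at $t=\pi\sqrt{-1}$, whereas Proposition~\ref{pr:egorov} applies
with $S=\C$.
\end{example}

\end{document}
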